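# Invertible piecewise hyperbolic surface maps have subexponential complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study invertible surface maps with finitely many smooth branches. The number of branches of the $n$th iterate meeting at a point is shown to grow subexponentially if the map is hyperbolic with singularities transversal to the cones, and also if the map is piecewise analytic. This removes the complexity hypothesis from the theory of SRB measures for such maps, and gives measures of maximal entropy for all piecewise analytic maps of positive entropy. A $C^\infty$ example shows that transversality to the unstable cones alone is not enough.

## 1. Introduction

Hyperbolic maps with discontinuities are a basic model of chaotic motion with impacts or switching. Their long-time behaviour is decided by a competition between the derivative, which stretches unstable curves, and the singular set, which breaks them.

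This paper concerns invertible maps of surfaces with finitely many branches. The breaking is measured by the *branching number*, or *complexity*, $b_n$: the largest number of branches of the $n$th iterate whose domains accumulate at one point.

The general theory of these maps is conditional. The theorems of Pesin [Pe], Sataev [Sa], Young [Yo], Chernov [Ch], Demers and Liverani [DL], Baladi and Gouëzel [BG] and Demers [De] all assume that some version of $b_n$ is beaten by the hyperbolicity, or assume a growth estimate in its place. Apart from maps with strong expansion, this has been checked for particular families. Among them are Sinai billiards (see [CM]), the regular branches of dispersing billiards with corners [DT], piecewise affine homeomorphisms (see [Bu3]), and polygonal billiards with contracting reflection laws [DLDG]. Without injectivity, $b_n$ can grow exponentially even for piecewise affine maps [KR]. To our knowledge, it was not known whether the hypothesis holds for all invertible maps of a general class. Our main result says that it does. The terms are defined in Section 2.

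**Theorem 1.1.** *Let $T$ be an invertible piecewise map of a surface.*

1. *If $T$ is hyperbolic, its singular curves are transversal to the unstable cones, and their images are transversal to the stable cones, then $b_n\le e^{C\sqrt n}$ for some $C$ and all $n\ge1$.*
2. *If $T$ is subanalytic, in particular if it is piecewise analytic, then $\frac1n\log b_n\to0$. No hyperbolicity is required.*

The transversality in part (1) is the one assumed in [DL]. We draw two consequences.

**Theorem 1.2.** *Let $T$ be a hyperbolic map of $M$ into itself whose singular curves are transversal to the unstable cones. Assume that their images are transversal to the stable cones, or that $T$ is piecewise analytic. Then $T$ has finitely many ergodic SRB measures, their basins cover Lebesgue almost all of $M$, and every SRB measure is a convex combination of them. For some $N\ge1$, each of them is an average of finitely many measures that are Bernoulli for $T^N$ and have exponential decay of correlations under $T^N$ for Hölder observables.*

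**Theorem 1.3.** *Every invertible piecewise analytic surface map with positive entropy has a measure of maximal entropy.*

The alternative assumption in Theorem 1.2 cannot be omitted.

**Theorem 1.4.** *There is a hyperbolic map of a quadrilateral into itself, with $C^\infty$ branches and $C^\infty$ singular curves transversal to the unstable cones, that has no SRB measure.*

Theorem 1.2 gives the finiteness of attractors conjectured by Palis [Pa] for every map of its class, not only for a dense set. Together with Theorem 1.4, it is the hyperbolic counterpart of the theorems of Buzzi [Bu1] and Tsujii [Ts1] on piecewise analytic expanding maps of the plane and of their $C^r$ counterexamples [Bu2, Ts2]. Theorem 1.3 extends Newhouse's theorem [Ne] to discontinuous surface maps. Earlier results of this kind concern piecewise affine homeomorphisms [Bu3] and hyperbolic maps with a complexity bound [De].

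Our starting point is an idea of Del Magno, Lopes Dias, Duarte and Gaivão [DLDG, Section 3]. They follow the sectors around a singular point and observe that a sector can be subdivided only if it contains a horizontal curve, which happens for just two sectors at each vertex. A related count appears in [DT]. That argument needs an invariant horizontal direction, which a general map lacks. We use the two halves of the stable cone instead, and count at the *image* of the vertex, where injectivity allows only two sectors to contain them. The images of the vertex may be exponentially many. However, a sector that splits twice within $L$ steps must have its vertex in a finite set depending only on $L$. So only boundedly many such splittings occur at each step, and all other splittings are too rare to matter.

Section 2 fixes the notation, and Section 3 proves Theorem 1.1. Theorem 1.2 is proved in Sections 4 and 5. Sections 6 and 7 contain the proofs of Theorems 1.3 and 1.4.

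## 2. Piecewise maps of surfaces

Let $\mathcal M$ be a Riemannian surface without boundary.

**Definition 2.1.** An *invertible piecewise map* is an injective map $T$ into $\mathcal M$, defined on a finite union of disjoint, relatively compact open sets $M_a\subset\mathcal M$, $a\in\mathcal A$, such that each $T|_{M_a}$ extends to an injective continuous map $T_a$ on $\overline{M_a}$. The *pieces* $M_a$ need not be connected. The *singular set* is $S=\bigcup_a\partial M_a$.

The inverse $T^{-1}$ is of the same kind, with pieces $T(M_a)$. We say that $T$ *maps $M$ into itself* if $M=\bigcup_a\overline{M_a}$ contains every $T(M_a)$.

For a word $w=w_0\dots w_{n-1}$ of length $|w|=n$, set
$$Z_w=\{x: T^ix\in M_{w_i}\text{ for }0\le i<n\},\qquad Y_w=T^n(Z_w),\qquad T_w=T_{w_{n-1}}\circ\dots\circ T_{w_0}.$$
For the empty word, $Z_w=Y_w=\mathcal M$. These sets are open, and $T_w$ is a homeomorphism from $\overline{Z_w}$ onto $\overline{Y_w}$. Injectivity gives
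$$Y_w\cap Y_{w'}=\emptyset\qquad\text{if } |w|=|w'|\text{ and }w\ne w'.\tag{2.1}$$
The *branching number of order $n$* is
$$b_n=\max_x\#\{w:|w|=n,\ x\in\overline{Z_w}\}.$$

**Definition 2.2.** The map $T$ is *hyperbolic* if the following hold.

- Each $T_a$ extends to a $C^2$ diffeomorphism defined near a compact neighbourhood $N_a$ of $\overline{M_a}$.
- Each $\partial M_a$ is covered by a finite family $\mathcal G_a$ of compact embedded $C^2$ arcs in the interior of $N_a$. These are the *singular curves*.
- There are continuous fields of closed cones $C^u,C^s$ on $\bigcup_a(N_a\cup T_aN_a)$, meeting only at $0$. Each cone consists of two opposite convex sectors, its *halves*.
- There is $\lambda>1$ such that, for $x\in N_a$, the map $DT_a$ sends nonzero vectors of $C^u(x)$ into the interior of $C^u(T_ax)$, the map $DT_a^{-1}$ sends nonzero vectors of $C^s(T_ax)$ into the interior of $C^s(x)$, and both expand these vectors by at least $\lambda$.

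A *$u$-curve* is a $C^1$ curve tangent to $C^u$. A curve is *transversal* to a cone if its tangent line lies outside the cone. The transversality conditions of Theorem 1.1 are:

**Condition T$^+$:** every $\gamma\in\mathcal G_a$ is transversal to $C^u$.

**Condition T$^-$:** for every $\gamma\in\mathcal G_a$, the arc $T_a\gamma$ is transversal to $C^s$.

Note that vectors outside $C^s$ stay outside $C^s$ under $DT_a$, and vectors outside $C^u$ stay outside $C^u$ under $DT_a^{-1}$.

**Definition 2.3.** Suppose that $\mathcal M$ is real analytic. The map $T$ is *subanalytic* if the sets $M_a$ and the graphs of the maps $T_a$ are subanalytic. It is *piecewise analytic* if the $M_a$ are semianalytic and each $T_a$ extends to an analytic diffeomorphism near $\overline{M_a}$.

Let $M^\infty$ be the set of points whose orbit is defined for all times in $\mathbb Z$. Invariant measures of $T$ are probability measures on $M^\infty$. The *entropy* of $T$ is the supremum of their entropies. An invariant measure of a hyperbolic map is *SRB* if its conditional measures on unstable manifolds are absolutely continuous. The *basin* of a measure is the set of points whose forward empirical measures converge to it.

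## 3. Bounds for the branching number

### 3.1. A counting lemma

Consider a forest arranged in levels $0,1,2,\dots$, in which every node of positive level has a parent on the preceding level. Fix $L\ge1$. A node *splits* if it has at least two children. It splits *early* if, in addition, one of its $L$ nearest ancestors splits.

**Lemma 3.1.** *Suppose that level $0$ has $r$ nodes, every node has at most $K\ge2$ children, and at most $E$ nodes of each level split early. Then level $n$ has at most $(r+KEn)K^{n/L+1}$ nodes.*

*Proof.* Delete the edges joining the nodes that split early to their children. The levels up to $n$ fall into at most $r+KEn$ trees. Along a descending path in one of them, the nodes that still have several children are more than $L$ levels apart. So there are at most $n/L+1$ such nodes on the path, and the tree has at most $K^{n/L+1}$ nodes on level $n$. ∎

### 3.2. Hyperbolic maps

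In this subsection $T$ is hyperbolic and satisfies T$^+$ and T$^-$. Put $K=\max(2,\#\mathcal A)$.

**Lemma 3.2.** *There is $k_0\ge1$ with the following property. Let $k\ge k_0$, and let $x_i\in N_{w_i}$ and $x_{i+1}=T_{w_i}x_i$ for $0\le i<k$. If a nonzero vector $v$ at $x_0$ is not interior to $C^s(x_0)$, then $DT_wv$ is interior to $C^u(x_k)$.*

*Proof.* By compactness there is $\alpha>0$ such that $C^u$ and $C^s$ are at angle at least $\alpha$, and the images $DT_aC^u$ and $DT_a^{-1}C^s$ are at angle at least $\alpha$ from the boundaries of the cones containing them.

Take unit vectors $e^u\in C^u(x_0)$ and $e^s\in DT_w^{-1}C^s(x_k)$. If $|v|=1$, then $v=pe^u+qe^s$ with $|p|\ge\sin\alpha$ and $|q|\le1/\sin\alpha$. We have $|DT_we^u|\ge\lambda^k$ and $|DT_we^s|\le\lambda^{-k}$. Hence the lines spanned by $DT_wv$ and $DT_we^u$ form an angle $O(\lambda^{-2k})$, which is less than $\alpha$ for large $k$. ∎

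Let $Q$ be a half of $C^s(y)$ or of $C^u(y)$, and put $Q_\varepsilon=\exp_y\{v\in Q:0<|v|<\varepsilon\}$. A set *approaches* $Q$ if it meets $Q_\varepsilon$ for every $\varepsilon>0$. It *contains* $Q$ if it contains $Q_\varepsilon$ for some $\varepsilon>0$.

**Lemma 3.3.**

1. *If $M_a$ approaches a half of $C^u(y)$, then it contains that half.*
2. *If $x\in\overline{Z_w}$ and $Y_w$ approaches a half of $C^s(T_wx)$, then it contains that half.*

*Proof.* The set $Q_\varepsilon$ is connected. For small $\varepsilon$, it is disjoint from any given compact arc that avoids $y$ or passes through $y$ transversally to the cone. So it suffices to cover the boundary of the open set near $y$ by finitely many such arcs.

For (1), this is T$^+$. For (2), let $n=|w|$. Near $T_wx$, the set $Y_w$ is the intersection of the images of $M_{w_i}$ under $T_{w_i\dots w_{n-1}}$, for $0\le i<n$. Its boundary is therefore covered by the corresponding images of the arcs of $\mathcal G_{w_i}$. These are transversal to $C^s$ after one step by T$^-$, and they remain so afterwards. ∎

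Fix a point $x$.

**Definition 3.4.** A *stable sector of order $n$* is a pair $(w,Q)$, where $|w|=n$, $x\in\overline{Z_w}$, and $Q$ is a half of $C^s(T_wx)$ contained in $Y_w$. Its *vertex* is $T_wx$.

By (2.1), **each point is the vertex of at most two stable sectors of a given order**.

The stable sectors form a forest. Indeed, let $(wa,Q')$ be a stable sector. Then $DT_a^{-1}$ maps $Q'\setminus\{0\}$ into the interior of a half $Q$ of $C^s(T_wx)$. Thus $Y_w\cap M_a=T_a^{-1}Y_{wa}$ approaches $Q$. By Lemma 3.3, $(w,Q)$ is a stable sector, which we call the parent of $(wa,Q')$. Opposite halves $Q'$ give opposite halves $Q$. So a sector has at most one child for each symbol $a$.

**Lemma 3.5.** *There is $C_1$ such that, for every $L\ge1$, the vertices of the stable sectors that split early lie in a set $V_L$ of at most $e^{C_1L}$ points. This set does not depend on $x$ or on the order.*

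*Proof.* Let $(w,Q)$ have vertex $y$ and two children, with last symbols $a\ne b$. Both $M_a$ and $M_b$ approach $Q$, so $\partial M_a$ approaches $Q$. Hence some singular curve $\gamma$ passes through $y$ with its tangent in $C^s(y)$.

Suppose that the ancestor $k$ levels above also splits, where $1\le k\le L$. Let $z$ be its vertex, and let $u$ consist of the last $k$ symbols of $w$. Then $z\in\overline{Z_u}$ and $y=T_uz$. Since $z$ lies in the closures of two pieces, it lies on $\partial M_{u_0}$, hence on some $\gamma'\in\mathcal G_{u_0}$. Thus $z$ belongs to
$$W(u,\gamma',\gamma)=\{z\in\gamma'\cap\overline{Z_u}:\ T_uz\in\gamma,\text{ and }\gamma\text{ is tangent to }C^s\text{ at }T_uz\}.$$
This set is compact. At the image of each of its points, $T_u\gamma'$ is transversal to $C^s$ by T$^-$, and hence to $\gamma$. So its points are isolated, and it is finite. Let $V_L$ be the union of the sets $T_uW(u,\gamma',\gamma)$ over $1\le|u|\le L$ and all $\gamma,\gamma'$.

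It remains to bound the size of $W=W(u,\gamma',\gamma)$ when $k=|u|>k_0$. By T$^+$, there is $\delta_0>0$ such that a $u$-curve shorter than $\delta_0$ meets each singular curve at most once. The derivatives of the branches are bounded, so there is $C_2$ with the following property. For $z\in W$, the subarc of $\gamma'$ of radius $e^{-C_2k}$ about $z$ has its $i$th image in $N_{u_i}$ for $i<k$, and its image under $T_u$ is shorter than $\delta_0$.

This last image is a $u$-curve, by T$^-$ and Lemma 3.2, so it meets $\gamma$ only once. Therefore the points of $W$ are at least $e^{-C_2k}$ apart along $\gamma'$. Since there are at most $K^k$ words of length $k$, the lemma follows. ∎

*Proof of Theorem 1.1(1).* Let $A_n$ be the number of stable sectors of order $n$. At most $2e^{C_1L}$ sectors of each order split early. Lemma 3.1 with $L=\lceil\sqrt n\rceil$ gives
$$A_n\le\big(2+2Kne^{C_1L}\big)K^{n/L+1}\le e^{C_3\sqrt n}\qquad(n\ge1),$$
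with $C_3$ independent of $x$.

Now let $w$ be any word of length $n$ with $x\in\overline{Z_w}$. Choose points $p_j\in Z_w\setminus\{x\}$ tending to $x$ along a limiting direction $v$. Let $x_i$ and $v_i$ be the images of $x$ and $v$ under the first $i$ branches. Then $T^ip_j$ tends to $x_i$ along the direction $v_i$. Let $m\le n$ be the last index for which $v_m$ is interior to $C^s(x_m)$, with $m=-1$ if there is none.

If $m\ge0$, then $Y_{w_0\dots w_{m-1}}$ approaches the half of $C^s(x_m)$ containing $v_m$. By Lemma 3.3(2), the first $m$ symbols form the word of a stable sector. There are at most $A_m$ possibilities for them.

By Lemma 3.2, $v_i$ is interior to $C^u(x_i)$ for $m+1+k_0\le i\le n$. For such $i<n$, the piece $M_{w_i}$ approaches the half $Q$ of $C^u(x_i)$ containing $v_i$, and so contains it by Lemma 3.3(1). Hence $x_i$ and $Q$ determine $w_i$. They then determine $x_{i+1}$ and the half containing $v_{i+1}$.

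Consequently, $w$ is determined by $m$, a stable sector of order $m$ (if $m\ge 0$), at most $k_0+1$ further symbols, and the choice of one half of an unstable cone. This gives
$$b_n\le2K^{k_0+1}\max_x\Big(1+\sum_{m=0}^nA_m\Big)\le e^{C\sqrt n}.\qquad∎$$

### 3.3. Subanalytic maps

We use the following standard facts [BM]. Relatively compact subanalytic sets are stable under Boolean operations and closure, and under images and preimages by maps with compact subanalytic graph. For such a set $X\neq\emptyset$, the frontier $\overline X\setminus X$ has smaller dimension than $X$, and sets of dimension $0$ are finite.

A compact subanalytic set of dimension at most one in a surface is a finite graph. Near a point $y$, it consists of finitely many *half-branches* issuing from $y$, which divide a small disc into wedges. In particular, an open subanalytic set has finitely many *local components* at $y$. These are the germs at $y$ of the components of its intersection with a small disc.

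*Proof of Theorem 1.1(2).* Choose $K\ge2$ larger than the number of half-branches of $S$ at any point. Fix $x$. A *sector of order $n$* is now a pair $(w,\Delta)$, where $|w|=n$, $x\in\overline{Z_w}$, and $\Delta$ is a local component of $Y_w$ at the vertex $y=T_wx$. Every word counted at $x$ in the definition of $b_n$ carries at least one sector.

The children of $(w,\Delta)$ are the images under $T_a$ of the local components of $\Delta\cap M_a$, for $a\in\mathcal A$. This makes the sectors into a tree.

Since $S\cup\partial Y_w$ is a finite graph, each half-branch of $S$ at $y$ is either contained in $\Delta$ or disjoint from it. If $\Delta$ contains $j$ of them, then $\Delta\setminus S$ has at most $j+1$ local components. So a sector has at most $K$ children, and it splits only if it contains a half-branch of $S$. By (2.1), distinct sectors of the same order and vertex are disjoint. Hence at most $K$ of them split.

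Suppose that $(w,\Delta)$ splits, and that its ancestor $k\le L$ levels above, with vertex $z$, splits as well. Let $u$ consist of the last $k$ symbols of $w$. Then $z\in S$, so $z\in\overline{Z_u}\setminus Z_u$ and $y=T_uz\notin Y_u$. On the other hand, $\Delta\subset Y_w\subset Y_u$ contains a half-branch of $S$ at $y$. Therefore $y$ belongs to
$$V_L=\bigcup_{1\le|u|\le L}\Big(\overline{S\cap Y_u}\setminus(S\cap Y_u)\Big).$$
This is a finite union of frontiers of sets of dimension at most one, so it is finite.

Thus at most $K\,\#V_L$ sectors of each order split early. Lemma 3.1 gives
$$b_n\le(1+K^2n\,\#V_L)K^{n/L+1}.$$
Hence $\limsup\frac1n\log b_n\le(\log K)/L$ for every $L$. ∎

## 4. Finiteness of the SRB measures

In this section and the next, $T$ satisfies the hypotheses of Theorem 1.2. By Theorem 1.1, $b_n$ grows subexponentially.

### 4.1. Known results

We use the following theorem of Young [Yo, Section 7] and Chernov [Ch, Theorem 1.1], which builds on [Pe, Sa].

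**Theorem 4.1.** *Let $F$ be a hyperbolic map of $M$ into itself with expansion constant $\Lambda$. Suppose that its singular set lies in a union $\Gamma$ of finitely many compact $C^2$ arcs transversal to the unstable cones, that at most $p$ of these arcs pass through any point, and that $p+1<\Lambda$. Then:*

1. *$F$ has an SRB measure.*
2. *Every SRB measure has finitely many ergodic components. Each of them is SRB, and is Bernoulli up to a finite cycle.*
3. *An SRB measure that is ergodic for all powers of $F$ has exponential decay of correlations for Hölder observables.*

We also use three standard facts of hyperbolic theory [Pe, Ch]. Let $\mathcal U$ be the class of $u$-curves in $M$ whose unit tangent is Lipschitz with a fixed large constant. Write $|\gamma|$ for length and $\ell$ for arclength measure.

**(U1)** For large $n$, the smooth branches of $T^n$ map curves of $\mathcal U$ to curves of $\mathcal U$.

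**(U2)** There is $D$ such that, if $\gamma\in\mathcal U$, $T^k$ is smooth on $\gamma$ and $|T^k\gamma|\le1$, then the derivatives of $T^k$ along $\gamma$ at any two points have ratio at most $D$.

**(U3)** Let $F=T^n$. A point $x$ with $\operatorname{dist}(F^jx,\Gamma)\ge\varepsilon\lambda^{-nj/2}$ for all $j\ge0$ has a local stable manifold whose size is bounded below in terms of $\varepsilon$. For fixed $\varepsilon$, the holonomy along these manifolds between nearby curves of $\mathcal U$ is absolutely continuous, with Jacobian bounded above and below.

### 4.2. Singular curves of the iterates

**Lemma 4.2.** *The singular set of $T^n$ lies in a union $\Gamma_n$ of finitely many compact $C^2$ arcs transversal to $C^u$. At most $p_n=q(b_1+\dots+b_n)$ of them pass through any point, where $q=\max_a\#\mathcal G_a$.*

*Proof.* For $|w|<n$, $a\in\mathcal A$ and $\gamma\in\mathcal G_a$, let
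$$E(w,a,\gamma)=\overline{Z_{wa}}\cap T_w^{-1}\gamma.$$
Considering the first time at which an orbit meets $S$ shows that these compact sets cover the singular set of $T^n$. No point lies in more than $p_n$ of them. By compactness, the same is true of sufficiently small neighbourhoods of them.

Near $E(w,a,\gamma)$, the set $T_w^{-1}\gamma$ is a $C^2$ curve, and it is transversal to $C^u$ by T$^+$. Cover $E(w,a,\gamma)$ by finitely many disjoint compact subarcs of this curve lying in its small neighbourhood. ∎

### 4.3. Growth lemma

Since $p_n$ is subexponential, we can fix a large $n$ with $D(p_n+1)\lambda^{-n}\le\frac12$. Put $F=T^n$ and $\Gamma=\Gamma_n$. Choose $\delta\in(0,1)$ so that every $u$-curve of length at most $\delta$ meets $\Gamma$ in at most $p_n$ points.

For $\gamma\in\mathcal U$ with $|\gamma|\le\delta$, define partitions $\mathcal P_j$ of $\gamma$ into arcs, up to finite sets. Let $\mathcal P_0=\{\gamma\}$. Given $\alpha\in\mathcal P_j$, cut $F^j\alpha$ at $\Gamma$ and apply $F$. Divide each resulting curve longer than $\delta$ into arcs of length between $\delta/2$ and $\delta$. The preimages in $\gamma$ of all the curves obtained form $\mathcal P_{j+1}$. Let $\Gamma^\varepsilon$ be the $\varepsilon$-neighbourhood of $\Gamma$.

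**Lemma 4.3** (Growth lemma). *There is $C$ such that, for all such $\gamma$, all $j\ge0$ and all $\varepsilon>0$,*
$$\sum_{\alpha\in\mathcal P_j,\ |F^j\alpha|<\varepsilon}|\alpha|\;+\;\ell\big(\gamma\cap F^{-j}\Gamma^\varepsilon\big)\le C\varepsilon\,(2^{-j}+|\gamma|).$$

*Proof.* The argument is the usual one (see [CM, DLDG]). Let $\zeta_j=\sum_{\alpha\in\mathcal P_j}|\alpha|/|F^j\alpha|$.

The arcs $\beta\in\mathcal P_{j+1}$ with $|F^{j+1}\beta|\ge\delta/2$ contribute at most $2|\gamma|/\delta$ to $\zeta_{j+1}$. Each $\alpha\in\mathcal P_j$ contains at most $p_n+1$ other arcs $\beta$. By (U2), each of these contributes at most $D\lambda^{-n}|\alpha|/|F^j\alpha|$. Hence
$$\zeta_{j+1}\le\tfrac12\zeta_j+2|\gamma|/\delta,\qquad\text{and so}\qquad\zeta_j\le2^{-j}+4|\gamma|/\delta.$$
The first term in the statement is at most $\varepsilon\zeta_j$. By transversality, $\ell(F^j\alpha\cap\Gamma^\varepsilon)\le C'\varepsilon$. So (U2) bounds the second term by $C'D\varepsilon\zeta_j$. ∎

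### 4.4. Proof of Theorem 1.2, except for the basins

Theorem 4.1 applies to $F$ by Lemma 4.2. A countable convex combination of SRB measures is SRB. Hence $F$ has only finitely many ergodic SRB measures $\mu'_1,\dots,\mu'_s$, and they generate all the others.

The averages $\mu_i=\frac1n\sum_{k<n}T^k_*\mu_i'$ are ergodic SRB measures of $T$. Every SRB measure of $T$ is an SRB measure of $F$, so it is a convex combination of the $\mu'_i$. By invariance, it is then a convex combination of the $\mu_i$.

Let $N/n$ be a large common multiple of the cycle lengths of the $\mu_i'$. The ergodic SRB measures of $T^N$ are the Bernoulli components of the $\mu'_i$. Theorem 4.1(3), applied to $T^N$, gives their exponential decay of correlations. ∎

## 5. The basins cover almost every point

Let $B$ be the union of the basins of $\mu_1',\dots,\mu'_s$ under $F$. The maps $T^k$ are continuous $\mu_i'$-almost everywhere, so the $F$-basin of $\mu'_i$ lies in the $T$-basin of $\mu_i$. It therefore suffices to show that $B$ has full measure. We follow the scheme of Bonatti and Viana [BV], as in [DLDG, Section 5]. All curves below belong to $\mathcal U$ and have length at most $\delta$.

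**Lemma 5.1.** *If $\ell(\gamma\cap B)>0$, then there is $c>0$ such that $\ell(\gamma'\cap B)\ge c$ for all $\gamma'$ sufficiently $C^1$-close to $\gamma$.*

*Proof.* By Lemma 4.3, almost every point of $\gamma$ satisfies the condition of (U3) for some $\varepsilon$. Choose a subset of $\gamma\cap B$ of positive measure, away from the endpoints, on which one $\varepsilon$ works. The stable manifolds of its points lie in $B$ and cross $\gamma'$. The bound on the Jacobian of the holonomy gives the claim. ∎

**Lemma 5.2.** *Every curve $\gamma$ satisfies $\ell(\gamma\cap B)>0$.*

*Proof.* Let $m_\gamma$ be normalized length on $\gamma$. The measure $\frac1k\sum_{j<k}F^j_*m_\gamma$ is an average of probability measures on the curves $F^j\alpha$, $\alpha\in\mathcal P_j$. Their densities with respect to normalized length lie between $D^{-1}$ and $D$.

Pairs consisting of a possibly degenerate curve and such a measure form a compact space. So a subsequence of the averages converges to
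$$\mu=\int m\,dP(\gamma',m),$$
where $P$ is a probability measure on pairs. By Lemma 4.3, $P$-almost every $\gamma'$ has positive length, and $\mu(\Gamma^\varepsilon)=O(\varepsilon)$. In particular, $F$ is continuous $\mu$-almost everywhere, and so $\mu$ is invariant.

Almost every $\gamma'$ is a limit of curves $F^j\alpha$ with $j\to\infty$. Along a subsequence their backward itineraries converge. Hence $\gamma'$ has preimages of all orders under suitable extended branches. These preimages lie in closures of pieces and shrink exponentially. For $\mu$-almost every point of $\gamma'$, the true backward orbit exists, and by (2.1) it follows these branches. Thus $\gamma'$ is an unstable manifold near almost every one of its points, and $\mu$ is SRB.

It follows that $\mu(B)=1$, so $\ell(\gamma'\cap B)>0$ for $P$-almost every $\gamma'$. By Lemma 5.1, some $F^j\alpha$ meets $B$ in positive measure. Hence so does $\gamma$. ∎

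*End of the proof of Theorem 1.2.* By Lemmas 5.1 and 5.2 and compactness, for each $\varepsilon>0$ there is $c(\varepsilon)>0$ such that $\ell(\gamma'\cap B)\ge c(\varepsilon)$ whenever $|\gamma'|\ge\varepsilon$.

Suppose that $\ell(\gamma\setminus B)>0$ for some $\gamma$. By Lemma 4.3, we can choose $\varepsilon$ so that, for every $j$, the arcs $\alpha\in\mathcal P_j$ with $|F^j\alpha|<\varepsilon$ cover less than half of $\gamma\setminus B$. The diameters of the $\mathcal P_j$ tend to $0$. The density theorem then gives arcs $\alpha_j\in\mathcal P_j$ with
$$|F^j\alpha_j|\ge\varepsilon\qquad\text{and}\qquad\ell(\alpha_j\cap B)/|\alpha_j|\to0.$$
By (U2) and the invariance of $B$, we get $\ell(F^j\alpha_j\cap B)\to0$, a contradiction. So $B$ has full measure on every curve, and Fubini's theorem completes the proof. ∎

## 6. Measures of maximal entropy

Let $T$ be piecewise analytic. Let $\Omega$ be the set of sequences $(x_i,a_i)_{i\in\mathbb Z}$ such that
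$$x_{i+1}=T_{a_i}x_i\qquad\text{and}\qquad x_i\in\overline{Z_{a_i\dots a_j}}\quad\text{for all }i\le j.$$
This is a compact set, invariant under the shift $\sigma$. The sequences with $x_i\notin S$ for all $i$ are exactly the orbits in $M^\infty$, labelled by their itineraries. We regard a neighbourhood of the pieces and their images as a smooth submanifold of some $\mathbb R^d$.

**Proposition 6.1.** *An ergodic measure $\nu$ on $\Omega$ with $\nu(x_0\in S)>0$ has zero entropy.*

*Proof.* By ergodicity, $x_0$ almost surely lies in one of the sets $T_w(S\cap\overline{Z_w})$. So the law $\eta$ of $x_0$ is carried by countably many points and $C^1$ arcs. If $\eta$ has an atom, then it is carried by a countable set, again by ergodicity. In that case put $J_n=0$.

Otherwise, recall that two arcs have only countably many transversal intersections. Hence the tangent line $E(x)$ to an arc through $x$ is defined $\eta$-almost everywhere, independently of the arcs chosen. It follows that $DT_{a_0}E(x_0)=E(x_1)$ almost surely. Let $J_n$ be the norm of $DT_{a_0\dots a_{n-1}}$ on $E(x_0)$.

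The map $T^{-1}$ is also piecewise analytic. Passing to it preserves the entropy and changes the sign of $\int\log J_1\,d\nu$, so we may assume that this integral is nonpositive. In both cases,
$$\frac1n\int\log(1+J_n)\,d\nu\to0.\tag{6.1}$$

We now argue as in the proof of Ruelle's inequality [Ru]. Fix $n$, let $w=a_0\dots a_{n-1}$, and let $[x]_t$ be the dyadic cube of side $t$ containing $x$. The partitions defined by $(w,[x_0]_t)$ increase as $t\to0$, and together they generate under $\sigma^n$. Therefore
$$n\,h(\nu)\le\limsup_{t\to0}\Big(H\big(w\mid[x_0]_t\big)+H\big([x_n]_t\mid w,[x_0]_t\big)\Big).$$
The first term tends to $H(w\mid x_0)\le\log b_n$.

For the second term, fix $\varepsilon>0$. Choose a set $X$ with $\eta(X)>1-\varepsilon$ that is a finite disjoint union of compact subsets of the arcs, or a finite set in the atomic case. If $t$ is small and $x_0\in X$, then $T_w(X\cap\overline{Z_w}\cap[x_0]_t)$ has diameter at most $C(1+J_n)t$. It therefore meets at most $C'(1+J_n)^d$ cubes. In all cases, $T_w(\overline{Z_w}\cap[x_0]_t)$ meets at most $e^{Cn}$ cubes. The constants do not depend on $n$ or $X$.

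Conditioning on the event $x_0\in X$ costs at most $\log2$. Hence
$$n\,h(\nu)\le\log b_n+\log(2C')+d\int\log(1+J_n)\,d\nu+C\varepsilon n.$$
Let $\varepsilon\to0$, divide by $n$, and apply (6.1) and Theorem 1.1(2). ∎

*Proof of Theorem 1.3.* Newhouse's theorem [Ne] states that entropy is an upper semicontinuous function of the invariant measure for every $C^\infty$ self-map of a compact manifold. We realize $\Omega$ as the natural extension of a subsystem of such a map.

Extend each $T_a$ to a compactly supported smooth map $G_a\colon\mathbb R^d\to\mathbb R^d$, and view these as self-maps of a large torus $\mathbb T^d$. Write $\mathcal A=\{0,\dots,K-1\}$. Choose smooth functions $\rho_a$ on $\mathbb R/\mathbb Z$ with $\rho_a=\delta_{ab}$ on $[\frac{2b}{2K},\frac{2b+1}{2K}]$. Define
$$\Phi(\tau,z)=\Big(2K\tau,\ \sum_a\rho_a(\tau)G_a(z)\Big).$$
The continuous map
$$(x_i,a_i)_{i\in\mathbb Z}\longmapsto\Big(\sum_{i\ge0}2a_i(2K)^{-i-1},\ x_0\Big)$$
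identifies $(\Omega,\sigma)$ with the natural extension of $\Phi$ restricted to the image.

So entropy is upper semicontinuous on the invariant measures of $\Omega$, and some ergodic measure $\nu$ maximizes it. The entropy of $\nu$ is at least that of $T$, which is positive. By Proposition 6.1, $\nu$ is carried by $M^\infty$. ∎

## 7. A hyperbolic map without SRB measures

As in Tsujii's expanding example [Ts2], we cut thin strips in half and stack the halves. Here the stable coordinate records the recent itinerary, and the singular curves use this record to locate the middle of each strip.

Let $h_0,h_1,h_*,h_2$ be the maps $y\mapsto(y+i)/10$ with $i=1,3,5,7$ respectively, and let $h_3=h_*\circ h_*$. For a word $u$ in the letters $0,1,*$, let $h_u$ be the corresponding composition, with the first letter applied first. Put $I_u=h_u([0,1])$.

A *clock word of type $(m,j)$*, where $m\ge1$ and $0\le j\le m$, is a word $u={*}P{*}P'$ in which $P$ and $P'$ are binary words of lengths $m-1$ and $j$. No clock word is a suffix of another, so the intervals $I_u$ are pairwise disjoint. Set
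$$c_u=\tfrac14\left(\tfrac54\right)^{m-1}\left(\tfrac58\right)^{j+m(m-1)/2}\le\tfrac14.$$

Fix a $C^\infty$ function $\chi\colon\mathbb R\to[0,1]$, supported in $(0,1)$ and equal to $1$ on $[\frac1{20},\frac{19}{20}]$. Define
$$\varphi=\sum_uc_u\,\chi\circ h_u^{-1},\qquad\psi=\sum_{u:\ j<m}c_u\,\chi\circ h_u^{-1}.$$
The terms have disjoint supports. A term of type $(m,j)$ has $C^r$ norm $O(c_u10^{r(2m+1)})$, which tends to $0$ as $m\to\infty$. Thus $\varphi$ and $\psi$ are $C^\infty$.

For a large constant $R$, let
$$M=\left\{(x,y):0\le x\le1,\ \tfrac1{20}+\tfrac xR\le y\le\tfrac{19}{20}-\tfrac xR\right\}.$$
Divide the interior of $M$ into five pieces, and define $T_a(x,y)=(x',h_a(y))$ as follows.

| $a$ | piece $M_a$ | $x'$ |
|---|---|---|
| $0$ | $0<x<\psi(y)/2$ | $\frac54x$ |
| $1$ | $\psi(y)/2<x<\psi(y)$ | $\frac54\left(x-\psi(y)/2\right)$ |
| $*$ | $\psi(y)<x<\varphi(y)$ | $\frac54x$ |
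| $2$ | $\varphi(y)<x<\frac45$ | $\frac54x$ |
| $3$ | $\frac45<x<1$ | $\frac54\left(x-\frac45\right)$ |

*Proof of Theorem 1.4.* All the images lie in $(0,1)\times[\frac1{10},\frac8{10}]\subset M$. They lie in disjoint horizontal strips. For $M_*$ and $M_3$, this is because points of $M_*$ have $y\in h_0([0,1])\cup h_1([0,1])$. So $T$ is injective.

In the coordinates $(x,Ry)$, the derivative of each branch is within $O(1/R)$ of $\operatorname{diag}(\frac54,\kappa)$, where $\kappa\in\{\frac1{10},\frac1{100}\}$. For large $R$, the map is therefore hyperbolic for the cones of slope $\frac1{10}$ about the two axes. In these coordinates, the singular curves are nearly vertical graphs and two segments of slope $\pm1$. Hence T$^+$ holds.

Consider the set $\mathcal T=\{0<x<\varphi(y)\}$. Let $(x,y)\in\mathcal T$ have image $(x',y')$, and let $u={*}P{*}P'$ be the clock word, of type $(m,j)$, with $y\in I_u$.

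- If $j<m$, then $\psi(y)=\varphi(y)$, and the point lies in $M_a$ with $a\in\{0,1\}$. Then $y'\in I_{ua}$, the word $ua$ has type $(m,j+1)$, and $0<x'<\frac58\varphi(y)=\varphi(y')$.
- If $j=m$, then the point lies in $M_*$. The word $u'={*}P'{*}$ has type $(m+1,0)$, and $y'=h_{u'}(z)$ with $z\in[\frac1{10},\frac8{10}]$. Hence $0<x'<\frac54c_u=c_{u'}=\varphi(y')$.

So $\mathcal T$ is forward invariant, and $m$ tends to infinity along every orbit in it. Consequently, the first coordinate tends to $0$.

Every other forward orbit that is defined for all times enters $\mathcal T$. Indeed, $\varphi$ vanishes on $h_2([0,1])$, so a point of $M_2$ stays in $M_2$ until it reaches $M_3$. Points of $M_3$ are sent to $x'<\frac14=\varphi(y')$.

Thus every such orbit converges to the side $\{x=0\}$, which is contained in $S$. By Poincaré recurrence, $T$ has no invariant probability measure on $M^\infty$, and in particular no SRB measure. ∎

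**Remark 7.1.** The sequence $b_n$ is submultiplicative. By Lemma 4.2 and Theorem 4.1, it must grow exponentially in this example. So Theorem 1.1(1) fails without T$^-$, and Theorem 1.1(2) fails for $C^\infty$ maps. We do not know whether the bound $e^{C\sqrt n}$ is optimal.
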